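# The endpoint of critical elliptic regularity, with an application to planar steady Navier–Stokes flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** Labutin proved that solutions of an elliptic pseudodifferential equation $Lu+P(VQu)=0$ with critical potential $V$ gain integrability if $VQu\in L^b_{\rm loc}$ for some $b>1$. We replace this hypothesis by an Orlicz condition with optimal exponent. We then treat the endpoint $b=1$. For potentials in the critical Lorentz space with second index in $(1,2]$, we give an algebraic condition that is necessary and sufficient for regularity, for elliptic systems of any order with variable coefficients. The same method shows that every $L^2_{\rm loc}$ weak solution of the unforced stationary Navier–Stokes equations in two dimensions is smooth.

## 1. Introduction

Let $X\subset\mathbb R^n$ be open. Let $L,P,Q$ be matrices of properly supported pseudodifferential operators of type $(1,0)$ and real orders $\alpha,\beta,\gamma$. Assume that $L$ is square and elliptic, and that $P$ acts on $\mathbb R^N$-valued functions. All operators are real; a complex system is regarded as a real one of twice the size. Put
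$$m=\alpha-\beta-\gamma,\qquad q=n/m,\qquad q'=n/(n-m),$$
and assume $0<m<n$. A *solution* of
$$Lu+P(VQu)=F\tag{1}$$
is a distribution $u$ satisfying (1) with $Qu$ and $VQu$ in $L^1_{\rm loc}$. The regularity statements below are local, so by pseudolocality they also hold on manifolds.

### Known results

**Without structure.** Labutin [La, Theorem 1.1] takes $F=0$, $V\in L^q$, $\alpha,\beta,\gamma\ge0$, and $u\in W^{s,p}$ with
$$\gamma\le s\le\alpha-\beta,\qquad \gamma>s-n/p>\alpha-\beta-n.\tag{2}$$
He concludes that $u\in W^{s,p+\varepsilon}_{\rm loc}$ for some $\varepsilon>0$. Condition (2) gives $VQu\in L^b_{\rm loc}$ with $b>1$. In this range, Y. Y. Li's theorem on integral inequalities [Li] yields $Qu\in L^t_{\rm loc}$ for all $t<\infty$; see also [BK], [Si]. For $b=1$ regularity can fail, already for $-\Delta u=u^{n/(n-2)}$ [Av].

**At the endpoint $b=1$.** Regularity is known for particular operators with antisymmetric potentials $\Omega$:

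- $-\Delta u=\Omega\cdot\nabla u$ with $n=2$ and $\Omega,\nabla u\in L^2$ (Rivière [R1]). This covers harmonic maps and $H$-surfaces, which Labutin lists as outside his theorem.
- The same system for $n\ge3$, with $\Omega\in L^{n,\rho}$, $\nabla u\in L^{n/(n-1),\rho'}$ and $\rho\le2$ (Bayer [Ba], who shows that $\rho\le2$ is needed and credits Guo and Xiang for the gauge construction when $\rho=2$).
- $-\Delta u=\Omega u$ (Rivière [R2]).
- Fractional Laplacians, possibly combined with Riesz transforms (Da Lio–Rivière [DR1], [DR2], Schikorra [Sc]).

**Planar steady Navier–Stokes.** Here the endpoint is $u\in L^2$. On $\mathbb T^2$, mean-zero solutions vanish if $u\in L^{2,1}$ (Lemarié-Rieusset [LR]), and more generally if $u\in L^2\cap B^{-1}_{\infty,1}$ (Cheskidov–Hou [CH]). Nontrivial solutions in a paraproduct sense exist in $\bigcap_{p<2}L^p$ (Ashkarian–Bhargava–Gismondi–Novack [ABGN]), and these authors leave the case $L^2$ open. Fujii [Fu] proved non-uniqueness in $L^2(\mathbb R^2)$ for some small forces in $\dot H^{-2}$.

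### New results

For $0\le\theta\le1$, write $f\in Z_\theta$ if every point has a neighbourhood $U$ such that
$$\int_U|f|\exp\big(c\log^\theta(2+|f|)\big)\,dx<\infty\quad\text{for some }c>0.$$
Thus $Z_0=L^1_{\rm loc}$, while $f\in Z_1$ means that $f$ is locally in $L^b$ for some $b>1$. Labutin's hypothesis corresponds to $\theta=1$.

**Theorem 1.** *Let $1\le\rho<\infty$, $1<r<q$, $V\in L^{q,\rho}_{\rm loc}$ and $F\in W^{-\beta,r}_{\rm loc}$. If $u$ solves (1) and $VQu\in Z_{1-1/\rho}$, then*
$$VQu\in L^r_{\rm loc},\qquad u\in W^{\alpha-\beta,r}_{\rm loc}.\tag{3}$$

Taking $\rho=q$, $F=0$ and $r$ close to $q$, we recover Labutin's theorem by Sobolev embedding.

For the next theorem, assume that $L,P,Q$ are classical, with principal symbols $\sigma_L,\sigma_P,\sigma_Q$. Let $\kappa(x,\cdot)$ be the inverse Fourier transform of $-\sigma_Q\sigma_L^{-1}\sigma_P(x,\cdot)$. Then $\kappa(x,z)$ is smooth for $z\ne0$ and homogeneous of degree $m-n$ in $z$.

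Fix smooth matrix fields $V_1,\dots,V_l$. Call $V$ *$\rho$-admissible* if $V=\sum_i\omega_iV_i$ with scalar $\omega_i\in L^{q,\rho}_{\rm loc}$. Define
$$\mathcal S_x=\operatorname{span}\{V_i(x)\kappa(x,z):1\le i\le l,\ z\ne0\}\subset\mathbb R^{N\times N}.$$
A space of matrices is *skew-triangular* if, in some basis and for some fixed block sizes, all its elements are block upper triangular with antisymmetric diagonal blocks.

**Theorem 2.**

*(a) Suppose that $\mathcal S_x$ is skew-triangular for every $x\in X$. Let $\rho,r,F$ be as in Theorem 1 and let $V$ be $\rho$-admissible. Then (3) holds for every solution with $VQu\in Z_{(1-2/\rho)_+}$.*

*(b) Suppose that some $\mathcal S_{x_0}$ is not skew-triangular. Let $1<\rho<\infty$ and $0\le\theta<1-1/\rho$. Then there are a $\rho$-admissible $V$, a smooth $F$ vanishing near $x_0$, and a solution $u$ such that*
$$|V||Qu|\in Z_\theta,\qquad VQu\notin Z_1.$$
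*Moreover $u\in W^{s,p}_{\rm loc}$ whenever $1<p<\infty$ and $s-n/p=\alpha-\beta-n$. In particular $Qu\in L^{q'}_{\rm loc}$, but $Qu\notin L^{q'+\varepsilon}_{\rm loc}$ for any $\varepsilon>0$.*

Hence, **for $1<\rho\le2$, all solutions with $\rho$-admissible potentials satisfy (3) if and only if every $\mathcal S_x$ is skew-triangular.** This includes Labutin's class $V\in L^q$ whenever $m\ge n/2$. The condition is pointwise: the basis and block sizes may vary arbitrarily with $x$. The exponent $1-2/\rho$ in (a) is optimal in general (Proposition 9).

**Theorem 3.** *Let $X\subset\mathbb R^2$ be open. Let $u\in L^2_{\rm loc}(X;\mathbb R^2)$ be divergence free and satisfy*
$$\int u\cdot\Delta\varphi+(u\otimes u):\nabla\varphi=0$$
*for all divergence-free $\varphi\in C_c^\infty(X;\mathbb R^2)$. Then $u$ is smooth. In particular, every stationary weak solution in $L^2(\mathbb T^2)$ is constant.*

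This settles the case left open in [ABGN].

### Examples

1. If $N=1$, skew-triangular means $\mathcal S_x=0$. So the exponent in Theorem 1 is optimal for every real scalar equation with $\sigma_P\sigma_Q\not\equiv0$. For $-\Delta u=Vu$ with $V\in L^{n/2}$ and $n\ge3$, it equals $1-2/n$.

2. Part (a) applies to $Lu+P(\sum_j\Omega_jQ_ju)=F$ with antisymmetric $\Omega_j$, whenever $L,P,Q_j$ have scalar principal symbols. This contains the regularity statements of [R1] and [Ba], and needs only $\nabla u,\ \Omega\cdot\nabla u\in L^1_{\rm loc}$ there.

3. Rivière's theorem holds for all $L^2$ potentials with components in a given matrix space exactly when that space is skew-triangular.

4. Rivière's theorem fails for the planar Lamé operator $\Delta+\lambda\nabla\operatorname{div}$, for every $\lambda>0$. Its fundamental solution is $a\log|z|\,I+b\,z\otimes z/|z|^2$ with $b\ne0$. The $z_2$-derivative at $(1,0)$ is $b\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. Multiplying by $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ gives a matrix with real eigenvalues $\pm b$, so (b) applies.

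**Scope.** For $\rho>2$, skew-triangularity is necessary for regularity at $b=1$ but not sufficient, and we do not classify that range. In particular we do not recover [R2] for $n\ge5$. Nor do we treat the Morrey potentials of [Sc] or the nonlocal potentials of [DR2].

**Method.** No gauge is constructed. We bound solutions of the adjoint equation at each point by a recursion over dyadic scales. Antisymmetry removes the linear term of the recursion, and what remains is quadratic in $V$.

Several ingredients have precedents. Subtracting a mean on each annulus is the device in the classical proof of Wente's inequality. Reduction to a dynamical system under a square-Dini condition appears, for a different problem, in Maz'ya–McOwen [MM]. Exponential bounds like (10) are known for positive kernels [FNV]. Singular solutions obtained by perturbing a one-dimensional model appear in [Fu] for an Oseen system.

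## 2. Preliminaries

Let $I_\sigma f=|\cdot|^{\sigma-n}*f$ and $\nu=\frac12\min(1,n-m)$. Functions on a ball $B$ are extended by zero. Matrices carry the operator norm, and $\operatorname{Sym}A=(A+A^T)/2$.

O'Neil's inequalities [ON] and duality give, for $1<b<q$,
$$\|vI_mf\|_b\le C_b\|v\|_{q,\infty}\|f\|_b,\qquad \|I_m(v\phi)\|_{b'}\le C_b\|v\|_{q,\infty}\|\phi\|_{b'}.\tag{4}$$
By Young's inequality, on bounded sets,
$$I_\sigma:L^a\to L^b\quad\text{if }1\le a,b\le\infty\text{ and }1/a-1/b<\sigma/n.\tag{5}$$
Let $v\in L^{q,\infty}(B)$, $f\in L^1(B)$ and $1<b<q$. Splitting $f$ into near and far parts, and using Hölder's inequality, we obtain
$$\begin{aligned}f\in L^b_{\rm loc}(B)&\ \Rightarrow\ vI_m|f|\in L^b_{\rm loc}(B),\\ f\in L^a_{\rm loc}(B),\ \tfrac1b>\tfrac1a-\tfrac\nu n&\ \Rightarrow\ vI_{m+\nu}|f|\in L^b_{\rm loc}(B).\end{aligned}\tag{6}$$
When $a=1$, the last function lies in $L^b(B)$.

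A *kernel on $B$ with majorant $v$* is a measurable square-matrix function $G(x,y)$ on $B\times B$, of class $C^1$ in $y\neq x$, such that
$$|G(x,y)|+|x-y|\,|\nabla_yG(x,y)|\le v(x)|x-y|^{m-n}.$$
We write
$$Tf(x)=\int_BG(x,y)f(y)\,dy,\qquad T^*\phi(y)=\int_BG(x,y)^T\phi(x)\,dx.$$

**Reduction of (1).** Let $E$ be a real, properly supported parametrix of $L$. Put $K=-QEP$, an operator of order $-m$. Locally its kernel satisfies $|\nabla_y^jK(x,y)|\le C|x-y|^{m-n-j}$ [St, Ch. VI]. In the classical case, the same bound applied to the lower order part gives
$$|K(x,y)-\kappa(x,x-y)|\le C|x-y|^{m+\nu-n}.\tag{7}$$

Let $u$ solve (1) and put $f=VQu$. Then $u=E(F-Pf)$ modulo smooth functions, so (3) follows once $f\in L^r_{\rm loc}$.

On a ball $B\Subset X$, pseudolocality gives $Qu=K(1_Bf)+h$ with $h\in W^{m,r}_{\rm loc}(B)$. Locally $h$ is a Bessel potential of an $L^r$ function, so $Vh\in L^r_{\rm loc}(B)$ by (4). Hence
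$$f-Tf\in L^r_{\rm loc}(B),\qquad G(x,y)=V(x)K(x,y),\quad v=C|V|.\tag{8}$$

## 3. Regularity for integral equations

In Lemmas 4 and 5, $B$ is an open ball of diameter $1$ and $\ell_k=2^{-k}$ for $k\ge0$. Fix $p_1\in(1,q)$ close to $q$ and $p_2\in(q,\infty)$ large, so that
$$\frac1{p_1}+\frac1{p_2}<1,\qquad \frac2{p_1}+\frac1{p_2}<1+\frac mn.$$
This is possible because $1/q=m/n<1$. For a kernel $G$ with majorant $v$, define
$$v_k=\sup_y\ \ell_k^{m-n/p_1}\|v\|_{L^{p_1}(B(y,2\ell_k))},\qquad \Lambda_k(y)=\int_{\ell_{k+1}\le|x-y|<\ell_k}G(x,y)\,dx.$$
In terms of the decreasing rearrangement $v^*$,
$$v_k\le C\sum_{j\ge k}2^{-(j-k)(n/p_1-m)}\,\ell_j^m\,v^*(\ell_j^n).$$
Since $n/p_1>m$, it follows that
$$\|(v_k)\|_{\ell^\rho}\le C\|v\|_{q,\rho}\qquad(1\le\rho\le\infty).\tag{9}$$

**Lemma 4.** *There are $\delta_0,C>0$, depending only on $n,m$, with the following property. Let $v$ be bounded with $\|v\|_{q,\infty}\le\delta_0$, and let $|g|\le1$, $\operatorname{Lip}g\le1$. Then $\phi=g+T^*\phi$ has a bounded solution on $B$, and*
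$$\|\phi\|_\infty\le C\exp\Big(C\sum_kv_k\Big).\tag{10}$$
*If moreover $\sum_k|\operatorname{Sym}\Lambda_k(y)|\le\frac12$ for all $y\in B$, then*
$$\|\phi\|_\infty\le C\exp\Big(C\sum_kv_k^2\Big).\tag{11}$$

*Proof.* Since $1<p_2'<q$, (4) gives a solution in $L^{p_2}(B)$ by a Neumann series. It is bounded by (5), because $v$ is bounded and $p_2>q$. Choose the representative for which the equation holds at every point. For $y\in B$ put
$$\phi_k(y)=g(y)+\int_{|x-y|\ge\ell_k}G(x,y)^T\phi(x)\,dx.$$
Then $\phi_0=g$ and $\phi_k\to\phi$ pointwise. Define the finite quantities
$$M_k=1+\max_{j\le k}\sup_B|\phi_j|,\qquad A_k=\max_{j\le k}\sup_{y\in B}\ell_j^{-n/p_2}\|\phi\|_{L^{p_2}(B(y,\ell_j))},\qquad \tilde v_k=\sum_{j\le k}2^{j-k}v_j.$$
By (9), $v_k\le\tilde v_k\le C\delta_0$. A covering argument and Hölder's inequality give, for $j\le k$,
$$\|\phi\|_{L^{p_2}(B(y,2\ell_j))}\le C\ell_j^{n/p_2}A_k,\qquad \ell_j^{m-n}\int_{B(y,2\ell_j)}v|\phi|\le Cv_jA_k.\tag{12}$$

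*Step 1: oscillation.* For $x,y\in B$ with $|x-y|<\ell_k$,
$$\begin{aligned}\phi(x)-\phi_k(y)={}&g(x)-g(y)+\int_{|z-y|\ge2\ell_k}\big(G(z,x)-G(z,y)\big)^T\phi(z)\,dz\\&-\int_{\ell_k\le|z-y|<2\ell_k}G(z,y)^T\phi(z)\,dz+\int_{|z-y|<2\ell_k}G(z,x)^T\phi(z)\,dz.\end{aligned}$$
If $\ell_j\le|z-y|<2\ell_j$ with $j<k$, then $|G(z,x)-G(z,y)|\le C2^{j-k}\ell_j^{m-n}v(z)$. So (12) gives
$$|\phi(x)-\phi_k(y)|\le\ell_k+C\tilde v_kA_k+w(x),\qquad w=I_m\big(1_{B(y,2\ell_k)}v|\phi|\big).\tag{13}$$
By (4), $\ell_k^{-n/p_2}\|w\|_{p_2}\le C\delta_0A_k$. Take $L^{p_2}$ averages in (13). Since $M_k$ and $A_k$ are nondecreasing, we get $A_k\le CM_k+C\delta_0A_k$. For small $\delta_0$ this yields
$$A_k\le CM_k.$$

We need a second bound for $w$. Apply (5), rescaled, with $1/a=1/p_1+1/p_2$ and $b=p_1'$. Our choice of $p_1,p_2$ permits this, and we obtain
$$\ell_k^{-n/p_1'}\|w\|_{L^{p_1'}(B(y,\ell_k))}\le Cv_kA_k.$$
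Combining this with (13) and Hölder's inequality gives
$$\ell_k^{m-n}\int_{B(y,\ell_k)}v(x)\,|\phi(x)-\phi_k(y)|\,dx\le C(\ell_k+\tilde v_k^2)M_k.\tag{14}$$

*Step 2: recursion.* By definition,
$$\phi_{k+1}(y)=\big(I+\Lambda_k(y)^T\big)\phi_k(y)+\int_{\ell_{k+1}\le|x-y|<\ell_k}G(x,y)^T\big(\phi(x)-\phi_k(y)\big)\,dx.$$
Every matrix satisfies $|I+\Lambda|^2\le1+2|\operatorname{Sym}\Lambda|+|\Lambda|^2$, and $|\Lambda_k|\le Cv_k$. With (14) we find
$$|\phi_{k+1}(y)|\le|\phi_k(y)|+\big(|\operatorname{Sym}\Lambda_k(y)|+C\ell_k+C\tilde v_k^2\big)M_k.\tag{15}$$
In particular $M_{k+1}\le(1+C\ell_k+C\tilde v_k)M_k$, which proves (10).

Under the additional hypothesis, sum (15) at a fixed $y$ and then take the supremum over $y$:
$$M_k\le2+\tfrac12M_k+C\sum_{j<k}(\ell_j+\tilde v_j^2)M_j.$$
The discrete Gronwall inequality and $\sum\tilde v_j^2\le4\sum v_j^2$ give (11). ∎

**Lemma 5.** *Let $1\le\rho<\infty$ and $c>0$. There is $\delta=\delta(n,m,\rho,c)>0$ with the following property. Suppose that $\|v\|_{q,\rho}\le\delta$ and that one of the following holds:*

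*(i) $\theta=1-1/\rho$;*

*(ii) $\theta=(1-2/\rho)_+$ and $\sum_k|\operatorname{Sym}\Lambda_k(y)|\le\delta$ for all $y\in B$.*

*Put $\Psi(t)=t\exp(c\log^\theta(2+t))$. If $h=Th$ and $\int_B\Psi(|h|)<\infty$, then $h=0$.*

*Proof.* For $J\ge1$ let $D_J=\{v>\delta2^{Jm}\}$. The weak $L^q$ bound gives
$$|D_J|\le C2^{-Jn},\qquad\int_{D_J}v\le C\delta\,2^{-J(n-m)}.$$
Consider the kernel $1_{B\setminus D_J}(x)G(x,y)$, with bounded majorant $v1_{B\setminus D_J}$. Mark the associated objects by a superscript $J$. We have $v_k^J\le\min(v_k,C\delta2^{(J-k)m})$, so (9) and Hölder's inequality give
$$\sum_kv_k^J\le C\delta J^{1-1/\rho},\qquad\sum_k(v_k^J)^2\le C\delta^2J^{(1-2/\rho)_+}.$$
The truncation preserves the cancellation in (ii), because
$$\sum_{k\le J}|\Lambda_k^J-\Lambda_k|+\sum_{k>J}|\Lambda_k^J|\le C2^{J(n-m)}\int_{D_J}v+C\sum_{k>J}v_k^J\le C\delta.$$

Let $g$ be as in Lemma 4. In both cases that lemma provides $\phi^J=g+(T^J)^*\phi^J$ with $\|\phi^J\|_\infty\le Ce^{C\delta J^\theta}$. Since $h-T^Jh=1_{D_J}h$, Fubini's theorem gives
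$$\int_Bh\cdot g=\int_{D_J}h\cdot\phi^J.$$
Splitting at the level $|h|=2^{J/2}$, we obtain
$$\Big|\int_Bh\cdot g\Big|\le Ce^{C\delta J^\theta}\Big(2^{J/2-Jn}+e^{-c(J\log\sqrt2)^\theta}\int_{\{|h|>2^{J/2}\}}\Psi(|h|)\Big).$$
If $C\delta\le c\log\sqrt2$, the right side tends to $0$ as $J\to\infty$, since $\theta<1$. Hence $h=0$. ∎

**Proposition 6.** *Let $B$ be any ball, and let $G$ be a kernel on $B$ with majorant $v\in L^{q,\rho}(B)$, $1\le\rho<\infty$. Let $f\in L^1(B)$ satisfy $f-Tf\in L^r_{\rm loc}(B)$, where $1<r<q$. Assume one of the following:*

*(i) $f\in Z_{1-1/\rho}$;*

*(ii) $f\in Z_{(1-2/\rho)_+}$ and, locally uniformly in $y\in B$,*
$$\lim_{R\to0}\int_0^R\Big|\operatorname{Sym}\int_{\partial B(y,\ell)}G(x,y)\,dS(x)\Big|\,d\ell=0.\tag{16}$$

*Then $f\in L^r_{\rm loc}(B)$.*

*Proof.* Suppose $f\in L^a_{\rm loc}(B)$ with $a\ge1$, and let $1<b\le r$ with $1/b>1/a-\nu/n$. We show that $f\in L^b_{\rm loc}(B)$. Starting from $a=1$, finitely many such steps prove the proposition.

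Fix $x_0\in B$. Choose $c>0$ so that $\Psi(|f|)$ is integrable near $x_0$, and take $\delta$ from Lemma 5. Let $B'=B(x_0,R/2)$ with $R$ small. Choose $\chi,\zeta\in C_c^\infty(B';[0,1])$ with $\chi=1$ near $x_0$, $\zeta=1$ on $\operatorname{supp}\chi$, and $|\nabla\zeta|\le C/R$. Then
$$\chi f-\zeta T(\chi f)=\chi(f-Tf)+\zeta\big(\chi Tf-T(\chi f)\big).$$
The commutator is bounded by $C_\chi vI_{m+\nu}|f|$, so the right side lies in $L^b(B')$ by (6).

Since $\rho<\infty$, we have $\|v1_{B(x_0,2R)}\|_{q,\rho}\to0$ as $R\to0$. By (4), $\zeta T$ is a contraction on $L^b(B')$ for small $R$. So there is $\tilde f\in L^b(B')$ such that $h=\chi f-\tilde f$ satisfies $h=\zeta Th$. Moreover $\Psi(|h|)$ is integrable, because $\Psi$ is increasing, $\Psi(2t)\le C\Psi(t)$ and $\Psi(t)\le C(1+t^b)$.

Rescale $B'$ to diameter $1$. The new kernel is $R^n(\zeta G)(x_0+Rx,x_0+Ry)$, where $\zeta$ acts in the first variable. Its majorant $R^mv(x_0+Rx)$ has $L^{q,\rho}$ norm at most $\delta$ for small $R$.

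In case (ii), write $\zeta(x)=\zeta(y)+O(|x-y|/R)$ in the original variables. The sum $\sum_k|\operatorname{Sym}\Lambda_k|$ for the new kernel is then bounded by the integral in (16) plus
$$\frac CR\int_{B(y,R)}v(x)|x-y|^{m+1-n}\,dx\le C\|v1_{B(x_0,2R)}\|_{q,\infty}.$$
So this sum is also at most $\delta$ for small $R$. Lemma 5 gives $h=0$, that is, $\chi f\in L^b$. ∎

**Proof of Theorem 1.** Apply Proposition 6(i) to (8). ∎

## 4. Proof of Theorem 2(a)

Recall that the radical of a unital algebra $\mathcal A$ of real matrices is the nilpotent ideal
$$\mathcal R=\{a\in\mathcal A:\operatorname{tr}(aa')=0\text{ for all }a'\in\mathcal A\},$$
and that $\mathcal A/\mathcal R$ is semisimple.

**Lemma 7.** *Suppose that every $\mathcal S_x$ is skew-triangular, and let $\Sigma\subset X$ be nonempty. Then there are an open set $U$ meeting $\Sigma$, a smooth map $A:U\to GL_N(\mathbb R)$, and fixed block sizes such that*
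$$A(x)\mathcal S_xA(x)^{-1}\subset\mathfrak b\qquad(x\in\Sigma\cap U).$$
*Here $\mathfrak b$ is the space of block upper triangular matrices with antisymmetric diagonal blocks.*

*Proof.* We use the following observation repeatedly. Suppose that subspaces $Y_x$, $x\in\Sigma\cap U$, are spanned by the values at $x$ of a family of smooth functions. Shrink $U$ around a point of $\Sigma\cap U$ where $\dim Y_x$ is maximal. Then $(Y_x)$ is the restriction to $\Sigma\cap U$ of a smooth trivial bundle over $U$. By taking orthogonal complements, the same holds for solution spaces of linear equations with smooth coefficients.

Apply this successively to the unital algebra $\mathcal A_x$ generated by $\mathcal S_x$, to its radical $\mathcal R_x$, and to the spaces $Y_x^j=\mathcal R_x^j\mathbb R^N$. These spaces form an invariant flag decreasing from $\mathbb R^N$ to $0$. After a smooth change of basis the flag is constant, so $\mathcal S_x$ is block upper triangular for $x\in\Sigma\cap U$.

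Each quotient $Y_x^j/Y_x^{j+1}$ is a semisimple $\mathcal A_x$-module. By hypothesis, $\mathbb R^N$ has a composition series whose factors carry inner products making $\mathcal S_x$ antisymmetric. By the Jordan–Hölder theorem, each $Y_x^j/Y_x^{j+1}$ carries such an inner product too.

For each $j$, apply the observation to the space of symmetric matrices $H$ satisfying $HS_j+S_j^TH=0$ for the $j$-th diagonal blocks $S_j$ of all $S\in\mathcal S_x$. This space contains a positive definite element. Extend it to a smooth section, which stays positive definite after shrinking $U$. Conjugating each block by $H^{1/2}$ proves the lemma. ∎

Now let $f=VQu$. Let $\Sigma$ be the closed set of points of $X$ near which $f$ lies in no $L^b$ with $b>1$. By (8) and Proposition 6(i), $f\in L^r_{\rm loc}(X\setminus\Sigma)$. It remains to prove that $\Sigma$ is empty.

Suppose it is not, and take $U,A$ from Lemma 7. Fix $b\in(1,r]$ with $1/b>1-\nu/n$. Let $B$ be a ball centred on $\Sigma$ with $3B\Subset U$, so small that the operator $T$ in (8) has norm at most $1/2$ on $L^b(B)$. Restrict $f$ to $B$, and put $v=C\sum_i|\omega_i|$ and $d=\operatorname{dist}(\cdot,\Sigma)$.

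*Step 1: $d\,f\in L^b_{\rm loc}(B)$.* Let $\chi\in C_c^\infty(B)$, $0<\lambda<1$ and $\eta=\chi\,(d-\lambda)_+$. Then $\eta f\in L^b(B)$, and $\eta$ is bounded and Lipschitz uniformly in $\lambda$. Hence
$$|\eta f-T(\eta f)|\le C|\chi|\,|f-Tf|+CvI_{m+\nu}|f|.$$
The right side lies in $L^b(B)$ and does not depend on $\lambda$. So $\|\eta f\|_b$ stays bounded as $\lambda\to0$, which proves the claim.

*Step 2: reduction to a triangular kernel.* Put $\kappa_i(x,z)=A(x)V_i(x)\kappa(x,z)A(x)^{-1}$, and let $\Pi$ be a linear projection onto $\mathfrak b$. The function $\kappa_i-\Pi\kappa_i$ is smooth, homogeneous in $z$, and zero for $x\in\Sigma\cap U$. So it is $O(d(x)|z|^{m-n})$ for $x\in B$. Using (7) and $d(x)\le d(y)+|x-y|$, we get
$$\big|A(x)V_i(x)K(x,y)A(y)^{-1}-\Pi\kappa_i(x,x-y)\big|\le Cd(y)|x-y|^{m-n}+C|x-y|^{m+\nu-n}.$$
Let $\tilde T$ have the $\mathfrak b$-valued kernel $\sum_i\omega_i(x)\Pi\kappa_i(x,x-y)$, and let $\tilde f=Af$. By (8), (6) and Step 1,
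$$\tilde f-\tilde T\tilde f\in L^b_{\rm loc}(B).$$

*Step 3: induction over the blocks.* The last block of $\tilde f$ satisfies an equation of this form with an antisymmetric kernel, for which (16) is trivial. By Proposition 6(ii), this block lies in $L^b_{\rm loc}(B)$. By (6), its contribution to the other equations also lies in $L^b_{\rm loc}(B)$. The same argument now applies to the preceding block, and so on.

Thus $f\in L^b_{\rm loc}(B)$. This is a contradiction, since $B$ is centred on $\Sigma$. ∎

## 5. Singular solutions

The next lemma is a form of the Conze–Guivarc'h description of distal linear groups [CG]. The proof is Burnside's trace argument.

**Lemma 8.** *If a linear space $\mathcal S\subset\mathbb R^{N\times N}$ is not skew-triangular, then some product $e^{S_J}\cdots e^{S_1}$ with $S_j\in\mathcal S$ has an eigenvalue of modulus less than $1$.*

*Proof.* These products form a group $\mathcal G$. If the conclusion fails, all eigenvalues of all its elements have modulus $1$.

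Take a composition series of $\mathbb R^N$ under $\mathcal G$, and consider the action on one factor. There $\mathcal G$ spans an algebra acting irreducibly. Its radical is zero, so its trace form is nondegenerate. Choose a basis $g_i$ of this algebra from $\mathcal G$. Since $|\operatorname{tr}(gg_i)|\le N$ for all $g\in\mathcal G$, the group is bounded on the factor, and therefore preserves an inner product there.

Differentiating shows that $\mathcal S$ preserves the series and is antisymmetric on each factor, a contradiction. ∎

**Proof of Theorem 2(b).** Let $x_0=0$.

*Step 0: the parametrix.* Write $LE=I-R$ with $R$ smoothing. Take a cutoff $0\le\chi\le1$, equal to $1$ near $0$, with support so small that $\|\chi R\chi\|_{L^2\to L^2}<1$. Replace $E$ by
$$E+E\chi(I-\chi R\chi)^{-1}\chi R.$$
This changes $E$ by a smoothing operator, and now $(I-LE)g$ vanishes near $0$ for every $g$.

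We shall find $V$ and a compactly supported $f\in L^1$ with $f\ne0$ and $f=VKf$. Then $u=-EPf$ has $VQu=f$, and it solves (1) with the smooth right side $F=(I-LE)Pf$.

*Step 1: the potential.* Apply Lemma 8 to $\mathcal S_0$. It gives a piecewise constant, $1$-periodic function $S:\mathbb R\to\mathcal S_0$ such that the monodromy matrix of $dc/d\tau=S(\tau)c$ has an eigenvalue of modulus less than $1$. Choose $\mu>0$ so that this modulus is less than $e^{-\mu}$ and no eigenvalue has modulus $e^{-\mu}$. Floquet theory gives two facts.

- There is a real solution $c_0\not\equiv0$ with $|c_0(\tau)|\le Ce^{-\mu\tau}$ for $\tau\ge0$.
- If $e^{\mu\tau}\phi\in L^\infty(\mathbb R)$, then $dc/d\tau=Sc+\phi$ has a unique solution with $e^{\mu\tau}c$ bounded, and $\|e^{\mu\tau}c\|_\infty\le C\|e^{\mu\tau}\phi\|_\infty$.

The map $(w_i)\mapsto\int_{S^{n-1}}\sum_iw_i(e)V_i(0)\kappa(0,e)\,de$ sends $L^\infty(S^{n-1})^l$ onto $\mathcal S_0$. Indeed, a linear functional vanishing on its range vanishes on every $V_i(0)\kappa(0,e)$. So there are bounded functions $w_i(\tau,e)$ with
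$$\int_{S^{n-1}}\sum_iw_i(\tau,e)V_i(0)\kappa(0,e)\,de=-S(\tau).$$

Fix $a$ with $\theta<a<1-1/\rho$. Write $t=\log(1/|x|)$ and $\tau=t^a$, and let $B=\{|x|<e^{-t_0}\}$ with $t_0$ large. Constants below do not depend on $t_0$. Define
$$\omega_i(x)=1_B(x)\,|x|^{-m}\tau'(t)\,w_i(\tau,x/|x|),\qquad V=\sum_i\omega_iV_i.$$
Then $\omega_i\in L^{q,\rho}$, because $\rho(1-a)>1$. Also $\|V\|_{q,\infty}\le C\tau'(t_0)$.

*Step 2: a model operator.* Put $\psi(t)=\tau'(t)e^{-\mu\tau}$ and $W(x)=1_B(x)|x|^{-n}\psi(t)$. Let $Y$ be the Banach space of functions on $B$ with norm $\|f/W\|_\infty$. For $f\in Y$, regard $c_f=\int_{|y|<e^{-t}}f$ as a function of $\tau$. Then
$$|c_f|+|dc_f/d\tau|\le C\|f\|_Y\,e^{-\mu\tau}.$$
Define $\Gamma(x)=\sum_i\omega_i(x)V_i(0)\kappa(0,x)$ and $T_0f=\Gamma c_f$.

Given $g\in Y$, solve $dc/d\tau=Sc+dc_g/d\tau$ by the second fact, extending the forcing by zero. Put $\mathcal Jg=\Gamma c+g$. Then $\|\mathcal J\|_{Y\to Y}\le C$. In polar coordinates,
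$$\frac{d}{d\tau}c_{\mathcal Jg}=Sc+\frac{dc_g}{d\tau}=\frac{dc}{d\tau}.$$
Both $c_{\mathcal Jg}$ and $c$ vanish at infinity, so they are equal. Hence $(I-T_0)\mathcal J=I$.

In the same way, $f_0=\Gamma c_0\in Y$ has $c_{f_0}=c_0$. So $f_0\ne0$ and $(I-T_0)f_0=0$.

*Step 3: perturbation.* Since $\psi'/\psi\to0$, we have $\psi(t')\le C_\eta\psi(t)e^{\eta|t-t'|}$ for all $t,t'\ge1$ and every $\eta>0$. Integrating in polar coordinates gives, for $x\in B$ and $0<\sigma<n$,
$$\int_{|y|<|x|}\frac{|y|}{|x|}W(y)\,dy\le C\psi(t),\qquad\int_{|y|\ge|x|/2}|x-y|^{\sigma-n}W(y)\,dy\le C_\sigma|x|^{\sigma-n}\psi(t).\tag{17}$$
Since $\int_{|y|<|x|}W\le Ce^{-\mu\tau}$, we also get
$$I_\sigma W(x)\le C_\sigma|x|^{\sigma-n}e^{-\mu\tau}.\tag{18}$$
By (7) and the smoothness of $\kappa$,
$$\big|K(x,y)-1_{\{|y|<|x|\}}\kappa(0,x)\big|\le\begin{cases}C|x|^{m-n}\big(|y|/|x|+|x|^\nu\big),&|y|<|x|/2,\\ C|x-y|^{m-n},&|y|\ge|x|/2.\end{cases}$$
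So (17) gives
$$|Kf(x)-\kappa(0,x)c_f|\le C\|f\|_Y\,|x|^{m-n}e^{-\mu\tau}\big(\tau'(t)+|x|^\nu\big).$$
Since $V_i(x)-V_i(0)=O(|x|)$, the operator $D=VK-T_0$ satisfies
$$\|D\|_{Y\to Y}\le C\big(\tau'(t_0)+e^{-\nu t_0}\big).$$
For large $t_0$ we may therefore define $f=(I-\mathcal JD)^{-1}f_0\ne0$. Then $(I-T_0)f=Df$, that is, $f=VKf$.

*Step 4: properties of $u$.* By (18), $|V||Qu|\le CW$. Moreover $W\in Z_\theta$, because
$$\int^\infty\exp\big(Ct^\theta-\mu t^a\big)\,dt<\infty.$$

Let $s-n/p=\alpha-\beta-n$, and let $L_s$ be a properly supported elliptic operator of order $s$. Then $L_sEP$ has order $-n/p'$, so locally $|L_su|\le CI_{n/p'}W$. This function lies in $L^p_{\rm loc}$ by (18). Hence $u\in W^{s,p}_{\rm loc}$.

Finally, suppose that $f\in Z_1$. Theorem 1 gives $f\in L^r(B)$ with $r=(1+q)/2$. For large $t_0$, $VK$ is a contraction on that space by (4), so $f=0$. This contradiction shows that $f\notin Z_1$. By Hölder's inequality, $Qu\notin L^{q'+\varepsilon}_{\rm loc}$. ∎

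The following example shows that the exponent in Theorem 2(a) cannot be lowered in general. That some failure occurs for $\rho>2$ and $n\ge3$ is due to Bayer [Ba].

**Proposition 9.** *Let $n\ge2$, $2<\rho<\infty$ and $0\le\theta<1-2/\rho$. Near $0\in\mathbb R^n$ there are antisymmetric $\Omega_j\in L^{n,\rho}$ and a solution of $-\Delta u=\sum_j\Omega_j\partial_ju$ with $|\Omega||\nabla u|\in Z_\theta$, such that $\nabla u$ lies in $L^{n/(n-1)}$ but in no higher Lebesgue space.*

*Proof.* Fix $\theta<a<1-2/\rho$. For $t=\log(1/|x|)>1$, put
$$\ell=|x|,\qquad e=x/\ell,\qquad\varepsilon=t^{(a-1)/2},\qquad c=\exp(-t^a).$$
Define $u=u_0(\ell)e_0+u_1(\ell)e$, with values in $\mathbb Re_0\oplus\mathbb R^n$, by $u_0'=\ell^{1-n}c$ and $u_1=\ell^{2-n}\varepsilon c$. Away from $0$,
$$-\Delta u=\ell^{-n}c\,\big(O(\varepsilon^2)\,e_0+O(\varepsilon)\,e\big).$$
With $\xi\wedge\eta=\xi\eta^T-\eta\xi^T$, set
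$$\Omega_j=\lambda_1\frac{x_j}{\ell^2}\,e_0\wedge e+\lambda_2\,e_0\wedge\partial_je.$$
Then
$$\sum_j\Omega_j\partial_ju=\frac1\ell\Big[\Big(\lambda_1u_1'+(n-1)\lambda_2\frac{u_1}\ell\Big)e_0-\lambda_1u_0'\,e\Big].$$
The $e$-component of the equation determines $\lambda_1=O(\varepsilon)$. Since $u_1'=O(\ell^{1-n}\varepsilon c)$, the $e_0$-component then determines $\lambda_2=O(\varepsilon)$.

Thus $|\Omega|\le C\varepsilon/\ell$, which lies in $L^{n,\rho}$ because $\rho(1-a)>2$. Also $|\nabla u|\asymp\ell^{1-n}c$, which gives the integrability claims. The equation holds across $0$, because $u\in W^{1,1}$ and $\ell^{n-1}|\nabla u|\to0$. ∎

## 6. Proof of Theorem 3

The kernel here is not antisymmetric. We verify (16) by using the equation a second time.

*Step 1: the integral equation.* Identify $\mathbb R^2$ with $\mathbb C$. Put $U=u_1+iu_2$, $f=U^2$ and $\partial=\frac12(\partial_1-i\partial_2)$. For a vector field $W$ we have $2\partial W=\operatorname{div}W+i\operatorname{curl}W$. Also
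$$\operatorname{div}(u\otimes u)=\partial f+\bar\partial|U|^2.$$
The hypotheses therefore give $\operatorname{Re}\partial U=0$ and $\operatorname{Im}(\Delta\partial U-\partial^2f)=0$. Hence
$$\Delta\partial U=\tfrac12\big(\partial^2f-\bar\partial^2\bar f\big).\tag{19}$$

Fix a disc $B\Subset X$, replace $f$ by $1_Bf\in L^1$, and set
$$\tilde U=\frac1{8\pi}\Big(\frac1z*f+\frac z{\bar z^2}*\bar f\Big).$$
We have $\Delta\partial=4\partial^2\bar\partial$ and, with $\delta$ the Dirac mass,
$$\bar\partial\frac1z=\pi\delta,\qquad\frac z{\bar z^2}=-\bar\partial\frac z{\bar z},\qquad\partial^2\frac z{\bar z}=\pi\delta.$$
So $\tilde U$ also satisfies (19) in $B$. By ellipticity, $H=U-\tilde U$ is smooth in $B$.

Multiplying by $U$ gives $f-Tf=UH\in L^2_{\rm loc}(B)$, where $T$ has the real-linear kernel
$$G(x,y)\xi=\frac{U(x)}{8\pi}\Big(\frac\xi{x-y}+\frac{(x-y)\,\bar\xi}{(\bar x-\bar y)^2}\Big),\qquad\xi\in\mathbb C.$$
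This is a kernel with $n=2$, $m=1$ and majorant $C|U|\in L^2=L^{2,2}$.

*Step 2: circle integrals.* Write
$$[U]_j(y,\ell)=\frac1{2\pi}\int_0^{2\pi}U(y+\ell e^{it})e^{-ijt}\,dt.$$
For each $y\in B$ and almost every $\ell<\operatorname{dist}(y,\partial B)$,
$$\int_{\partial B(y,\ell)}G(x,y)\xi\,dS(x)=\tfrac14\big([U]_1\,\xi+[U]_{-3}\,\bar\xi\big).$$
The real part of $[U]_1$ is the mean normal component of $u$ on the circle. It vanishes because $\operatorname{div}u=0$. So $\xi\mapsto[U]_1\xi$ is antisymmetric, and (16) reduces to
$$\lim_{R\to0}\int_0^R\big|[U]_{-3}(y,\ell)\big|\,d\ell=0\quad\text{locally uniformly in }y.\tag{20}$$

*Step 3: proof of (20).* The smooth part $H$ contributes $O(R)$. For $\tilde U$, put $z=\ell e^{it}$ and expand the two convolution kernels in geometric series. Their coefficients of $e^{-3it}$ are:

| kernel | $\lvert w\rvert<\ell$ | $\lvert w\rvert>\ell$ |
|---|---|---|
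| $1/(z-w)$ | $w^2/\ell^3$ | $0$ |
| $(z-w)/(\bar z-\bar w)^2$ | $0$ | $5\ell^5/\bar w^6-4w\ell^3/\bar w^5$ |

By Fubini's theorem, for each $y$ and almost every $\ell$,
$$\big|[\tilde U]_{-3}(y,\ell)\big|\le C\int|f(y+w)|\min\Big(\frac{|w|^2}{\ell^3},\frac{\ell^3}{|w|^4}\Big)\,dw.$$
Integrating in $\ell$, we obtain
$$\int_0^R\big|[\tilde U]_{-3}\big|\,d\ell\le C\int|f(y+w)|\min\Big(1,\frac{R^4}{|w|^4}\Big)\,dw\le C\int_{B(y,\sqrt R)}|f|+CR^2\|f\|_1.$$
Since $f\in L^1$, the right side tends to $0$ uniformly in $y$. This proves (20).

*Step 4: conclusion.* Proposition 6(ii), with $\rho=2$, gives $f\in L^r_{\rm loc}(B)$ for all $r<2$. By (5), $U=\tilde U+H$ lies in $L^p_{\rm loc}(B)$ for all $p<\infty$.

If $U\in W^{j,p}_{\rm loc}$ for all $p<\infty$, then so is $U^2$, and (19) gives $U\in W^{j+1,p}_{\rm loc}$ for all $p<\infty$. Hence $u$ is smooth. On $\mathbb T^2$ we may now test the equation with $u$, which gives $\int|\nabla u|^2=0$. ∎
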